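# Allocating Items to Subadditive Bidders When Sales Can Be Cancelled

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sellers of advertising slots or computing capacity must answer requests as they arrive, but can often take items back later for a fee. With a single item and a fee of $f$ times the cancelled value, the best worst-case competitive ratio is of order $\log(2+f)$. Much less is known when bidders value bundles. For subadditive valuations over $m$ items, the best guarantee we know of is $O(\log m)$, even when cancellation is free. This paper removes the dependence on $m$. With free cancellation, a randomized algorithm has competitive ratio arbitrarily close to $4+4\sqrt2<9.66$. For every fee, the optimal ratio is $\Theta(\log(2+f))$, so the problem is within a constant factor of the single-item problem. No prior, samples, or random arrival order are needed. The starting point is that a draw from a stochastic rule is exchangeable with a replay of that rule, whatever unobserved forces shaped it. The same construction gives a one-pass auction whose equilibria achieve a constant fraction of the optimal welfare under arbitrarily correlated values.

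## 1 Introduction

Platforms that sell advertising slots, cloud capacity, or reservations receive requests over time. Each customer wants an immediate answer, and the platform does not know who will come next. A common remedy is to make sales provisional. The platform may reclaim some of what it sold, and compensates the customer in proportion to the harm. How much of the welfare attainable in hindsight can it then guarantee?

For one item this is the *buyback problem* of Babaioff, Hartline and Kleinberg (2009) and Constantin et al. (2009), and the answer is known. For many items and free cancellation, a greedy algorithm obtains half of the optimum if valuations are XOS, that is, maxima of additive functions (Dobzinski, Nisan and Schapira, 2005). That algorithm divides the value of each bundle among its items, and reclaims an item when a newcomer attaches more to it.

The broadest standard class without complements is that of subadditive valuations. Here the value of a bundle cannot be divided among its items without losing a factor of order $\log m$. Constant guarantees have recently been found when the seller knows the bidders' distributions or has samples from them. These methods protect a bidder using simulated competitors, which a worst-case sequence does not supply. To our knowledge it has remained open whether a constant is possible in the worst case, even with free cancellation.

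One step in our approach resembles an idea of Athey, Imbens and Ji (2026). They study content selected by a stochastic algorithm whose inputs the analyst does not observe. The realized selection and an unexposed replay are exchangeable, so an antisymmetric comparison of the two is balanced regardless of the unobserved inputs. In our problem the unobserved input is the future, and the stochastic selection is the vector of competing bids. A bidder who bids a replay of that vector keeps half of her value in expectation.

The first contribution is a constant-competitive algorithm with free cancellation. The minimax theorem replaces the replay, which the seller cannot perform, by a lottery that works against every future. Each such lottery also harms the other bidders, and an item may be contested arbitrarily often. The main new step is to discount bids on an item geometrically in the number of times it has been requested. Each bidder's guarantee then covers the harm she does to all her predecessors, and the harm they do to her becomes an ordinary item price.

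The second contribution determines the optimal ratio for every fee, up to a constant factor. Write $R(f)$ for the infimum of the competitive ratios attainable uniformly over the numbers of bidders and items. We show that

$$2\le R(0)\le 4+4\sqrt2,\qquad 1+\tfrac12\lfloor\log_2(1+f)\rfloor\le R(f)\le 78\,\bigl(3+\log_2(1+f)\bigr).$$

The third contribution concerns strategic bidders. We give an auction in which each bidder sends one short message and every equilibrium is approximately efficient, whatever the correlation among valuations.

The results concern what can be guaranteed online. Our algorithm may take time exponential in $m$, and we do not determine the best constants.

## 2 Related Literature

One literature studies online selection with cancellation fees. After the two papers cited above, Ashwinkumar and Kleinberg (2009) found the optimal randomized ratio for a single item and for matroids. Ekbatani, Feng and Niazadeh (2023) treat matching. Free cancellation in matching is studied as *free disposal* by Feldman et al. (2009) and Fahrbach et al. (2020). We borrow from Ashwinkumar and Kleinberg the device of rounding to a randomly shifted geometric grid. In these papers each cancelled assignment has a value of its own, whereas here the harm depends jointly on everything the bidder loses.

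A second literature approximates subadditive valuations by XOS valuations, at a loss of $\Theta(\log m)$ (Dobzinski, 2007; Bhawalkar and Roughgarden, 2011). Combined with the greedy algorithm, this gives the $O(\log m)$ benchmark for our problem at $f=0$. Dütting and Kesselheim (2017) find that a nearly logarithmic loss is unavoidable for best-response dynamics with item bids. A logarithmic loss also appears in the subadditive extension of the reduction of Chawla and Dang (2026a). Our argument does not pass through XOS valuations.

A third literature forbids cancellation but assumes independently drawn valuations. For subadditive bidders, Dütting, Kesselheim and Lucier (2020) obtained the ratio $O(\log\log m)$, and Correa and Cristi (2023) obtained a constant using random item scores. MacRury et al. (2026) give efficient algorithms, and a recent preprint (arXiv:2612.11643) gives an efficient guarantee of $1/4$. A single sample per bidder suffices for a constant, for XOS bidders (Dütting et al., 2024) and for subadditive bidders (Chawla and Dang, 2026b). We also use random scores, but have no information about the future.

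The closest technical antecedent is the analysis of simultaneous auctions by Feldman, Fu, Gravin and Lucier (2013), which builds on the rounding of Feige (2009). They show that bidding an independent copy of the competing prices wins half of a subadditive value. This is the auction form of the replay comparison, and our Lemma 1 is its minimax version. Dütting, Kesselheim and Lucier (2020) also use a zero-sum game to obtain robust guarantees. Multiplicative price updates go back at least to Awerbuch, Azar and Plotkin (1993). What we add is the discounting of scores in Section 5 and the control of cancellation losses in Section 6.

## 3 Set Up

There is a set $M$ of $m$ items, and bidders $t=1,\dots,n$ arrive in order. Bidder $t$ has a valuation $v_t:2^M\to\mathbb R_+$, revealed on arrival.

**Assumption 1 (Subadditivity).** *Each $v_t$ is monotone, $v_t(\emptyset)=0$, and $v_t(S\cup T)\le v_t(S)+v_t(T)$ for all $S,T$.*

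**Assumption 2 (Oblivious Sequence).** *The valuations and their order are arbitrary, but are fixed before the seller randomizes.*

On arrival, bidder $t$ receives an initial bundle $I_t$. Her bundle may later shrink but never grow, and bundles are disjoint at all times. Let $F_t\subseteq I_t$ be her final bundle. Given a fee $f\ge0$, the payoff is $\sum_t\Pi_t$, where

$$\Pi_t=v_t(F_t)-f\,\bigl(v_t(I_t)-v_t(F_t)\bigr).$$

The benchmark is $\mathrm{OPT}=\max\sum_t v_t(O_t)$, taken over disjoint bundles $O_1,\dots,O_n$.

**Definition 1 (Competitive Ratio).** An algorithm is *$c$-competitive* if $\mathbb E[\sum_t\Pi_t]\ge\mathrm{OPT}/c$ for every sequence satisfying Assumptions 1 and 2.

**Example 1 (A Single Item).** With $m=1$, the payoff is the value of the final owner minus $f$ times the values of the cancelled owners. This is the classical buyback problem.

**Example 2 (A Covering Valuation).** Let $M=\mathbb F_2^d\setminus\{0\}$, and let $v(T)$ be the smallest codimension of a linear subspace disjoint from $T$. Intersecting subspaces shows that $v$ is subadditive, and $v(M)=d$. We return to this standard example in Section 9.

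For $z\in\mathbb R_+^S$ we write $|z|=\sum_j z_j$ and $z(T)=\sum_{j\in T}z_j$, and we set $z_j=0$ outside $S$. We abbreviate $\{j\in S:z_j>y_j\}$ to $\{z>y\}$.

## 4 Replays and a Robustness Result

Suppose a bidder wants the set $S$ and faces a random vector $y$ of competing bids. Let $y'$ be an independent replay of $y$. The difference $y'-y$ is antisymmetric in the exchangeable pair, so the sets $\{y'\ge y\}$ and $\{y\ge y'\}$ have the same law. They also cover $S$. Hence

$$\mathbb E\,v(\{y'\ge y\})\ge v(S)/2,\qquad \mathbb E|y'|=\mathbb E|y|. \tag{1}$$

Because (1) holds for every law of $y$, a single lottery works against all competing bids.

**Lemma 1 (Robust Lottery).** *Let $v$ satisfy Assumption 1, let $v(S)>0$, and let $0<\varepsilon<1/2$. There is a random vector $z\in(0,\infty)^S$, with mean $\sigma$, such that*

$$\mathbb E\,v(\{z>y\})\ \ge\ (\tfrac12-\varepsilon)\,v(S)+|\sigma|-|y|\qquad\text{for all }y\in\mathbb R_+^S. \tag{2}$$

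*With $K=\lceil 2m/\varepsilon\rceil$, the vector $z$ can be taken uniform on a list of $O(m^3\varepsilon^{-2}\log K)$ vectors with coordinates in $\{i\,v(S)/K:1\le i\le K+1\}$.*

All proofs are collected in Appendix A.

**Remark 1.** The term $|\sigma|$ enters (2) with a positive sign. A lottery that bids more is more harmful to others, but it comes with a correspondingly larger guarantee. We use this surplus to pay for the harm.

## 5 Discounted Scores

Suppose each bidder $t$ requests a set $S_t$ and has a lottery $z_t\in\mathbb R_+^{S_t}$ with mean $\sigma_t$. If the draws were compared directly, (2) would charge each bid once for every other bidder who requests the item. The surplus $|\sigma_t|$ cannot cover an unbounded number of charges. We therefore discount later bids. Set

$$\rho=\sqrt2,\qquad \kappa=\frac{\rho-1}{2},\qquad \lambda=\frac1{2\rho}.$$

**Definition 2 (Weights, Scores and Prices).** The *weight* of item $j$ at time $t$ is

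$$w_{tj}=\rho^{\,\#\{s<t:\ j\in S_s\}}.$$

Given a participation rate $\theta$, the *score* of bidder $t$ for item $j$ is $b_{tj}=\xi_t z_{tj}/w_{tj}$. Here $\xi_t$ is Bernoulli with mean $\theta$, and all the $\xi_t$ and $z_t$ are independent. The *prices* start at $P_1=0$ and evolve by

$$P_{t+1,j}=\begin{cases}\rho\,(P_{tj}+\sigma_{tj})&\text{if } j\in S_t,\\ P_{tj}&\text{otherwise.}\end{cases} \tag{3}$$

The competition faced by bidder $t$, measured in her own units, is

$$C_t=\sum_{s\ne t}\ \sum_{j\in S_t}\frac{w_{tj}}{w_{sj}}\,\sigma_{sj}.$$

In particular,

$$\mathbb E\sum_{j\in S_t}w_{tj}\sum_{s\ne t}b_{sj}=\theta\,C_t. \tag{4}$$

**Lemma 2 (Accounting).** *For any requests and lotteries, prices are nondecreasing and*

$$\sum_{t=1}^n\Bigl(\lambda P_t(S_t)+|\sigma_t|-\kappa C_t\Bigr)\ \ge\ \lambda\,|P_{n+1}|.$$

**Remark 2.** Prices respond to the mean of a lottery and never to its realization. Requests based on prices are therefore deterministic, and each bidder's draw is independent of the scores she faces. This independence is what allows us to apply (2).

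## 6 The Algorithm and Its Guarantee

When $f=0$ it would suffice to keep each item with its highest score. A positive fee calls for two modifications. First, we compare scores on a coarse grid, so that only a higher grid level triggers a cancellation. Second, we withhold at the outset those items that a weak later competitor could take at great harm to the bidder. No fee is due on an item that was never handed over.

Fix $0<\varepsilon<1/4$, $\gamma>1$ and an integer $\ell\ge1$ such that

$$r\equiv\gamma^\ell\ \ge\ 1+f\ell/\varepsilon. \tag{5}$$

Put $\alpha=\frac12-2\varepsilon$ and $\theta=\kappa/\gamma$. The seller draws one offset $k$ uniformly from $\{0,\dots,\ell-1\}$, independently of everything else. The *level* of a score is

$$L_k(x)=\Bigl\lfloor\frac{\log_\gamma x-k}{\ell}\Bigr\rfloor\quad(x>0),\qquad L_k(0)=-\infty.$$

Write $\langle w_t,g\rangle=\sum_{j\in S_t}w_{tj}g_j$. When bidder $t$ arrives, the seller takes four steps, breaking all ties by fixed rules.

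*1. Request.* Choose $S_t$ to maximize $\alpha v_t(S)-\lambda P_t(S)$. If the maximum is zero, take $S_t=I_t=\emptyset$ and move to the next bidder.

*2. Score.* Let $z_t$ be the lottery of Lemma 1 for $(v_t,S_t,\varepsilon)$. Draw the scores $b_t$ and update the prices by (3).

*3. Withhold.* For $j\in S_t$ let $h_{tj}=\max_{s<t}b_{sj}$, with an empty maximum equal to zero. For $g\in\mathbb R_+^{S_t}$ define

$$\Psi_t(g)=\frac1\ell\sum_{i=0}^{\ell-1}\mathbb E_{z_t}\,v_t\bigl(\{j\in S_t:\ L_i(z_{tj}/w_{tj})>L_i(g_j)\}\bigr).$$

Choose $g_t$ to minimize $\Psi_t(g)+(\gamma/\varepsilon)\langle w_t,g\rangle$ over $g\ge h_t$. This choice uses neither the realized offset nor bidder $t$'s own draw.

*4. Allocate.* Give the bidder $I_t=\{j\in S_t:L_k(b_{tj})>L_k(g_{tj})\}$, reclaiming these items from their current holders.

**Lemma 3 (Individual Guarantee).** *Suppose Assumptions 1 and 2 and condition (5) hold. Then the minimum in Step 3 is attained, and*

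$$\mathbb E[\Pi_t]\ \ge\ \frac\theta\ell\Bigl(\alpha\,v_t(S_t)+|\sigma_t|-\kappa C_t\Bigr).$$

Summing over bidders and applying Lemma 2 gives the main result.

**Theorem 1 (Competitive Ratio).** *Under (5) the algorithm is $c$-competitive with*

$$c=\frac{(4+4\sqrt2)\,\gamma\ell}{1-4\varepsilon}.$$

*Consequently $R(0)\le4+4\sqrt2$, and $R(f)\le78\,(3+\log_2(1+f))$ for every $f\ge0$.*

**Remark 3.** The algorithm does not need to know $n$, and never consults a valuation after that bidder's turn. Between arrivals it stores one weight, price, highest score and holder per item.

## 7 Lower Bounds

The logarithmic dependence on the fee is necessary already for one item. This is due to Ashwinkumar and Kleinberg (2009), and we include a short proof of a weaker form of their bound. With many items, some loss remains even when cancellation is free.

**Theorem 2 (Lower Bounds).** *For every $f\ge0$,*

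*(i) $R(f)\ge1+\frac12\lfloor\log_2(1+f)\rfloor$, and*

*(ii) $R(f)\ge2$.*

*Together with Theorem 1, this gives $R(f)=\Theta(\log(2+f))$.*

## 8 Strategic Bidders with Correlated Values

So far the seller has observed the valuations. Suppose instead that they are private, and that bidders are risk neutral with quasilinear utility. Simultaneous item auctions have approximately efficient equilibria for independent subadditive valuations, but can lose a polynomial factor under correlation (Feldman et al., 2013). Indeed, any simultaneous protocol with polynomial communication loses a polynomial factor in the worst case (Dobzinski, Nisan and Oren, 2014). One sequential pass avoids this loss.

**Definition 3 (The Discounted Score Auction).** Bidders move once each, in order, and observe earlier messages. Bidder $t$ announces a set $S_t$ and a finite lottery on $\mathbb R_+^{S_t}$. After the last message, the seller draws scores as in Definition 2 with $\theta=\kappa$. Each item goes to the bidder with the strictly highest positive score, if there is one. Bidder $t$ pays

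$$\pi_t=\kappa\bigl(\lambda P_t(S_t)+|\sigma_t|-\kappa C_t\bigr).$$

The last term is a rebate for the competition she faces. An individual payment can be negative, but total revenue is nonnegative by Lemma 2.

Fix $0<\varepsilon<1/2$. Call a message *safe* for $v$ if it is empty, or consists of a set $S$ with $v(S)>0$ and the lottery of Lemma 1. A safe message is described by the number $v(S)$ and $\mathrm{poly}(m,1/\varepsilon)$ further bits. We take finitely many types and any finite message set containing their safe messages, so that equilibria exist. A type consists of a valuation and any signals about the others.

**Theorem 3 (Correlated Values).** *Suppose Assumption 1 holds. For every joint distribution of types, every Bayes–Nash equilibrium of the discounted score auction has expected welfare at least*

$$\frac{1-2\varepsilon}{4+4\sqrt2}\ \mathbb E[\mathrm{OPT}].$$

**Remark 4.** We do not claim that the auction is truthful, or that bidders send safe messages in equilibrium. The proof uses only that each bidder does at least as well as a safe message would guarantee.

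## 9 Comparison with Supporting-Price Analyses

The greedy algorithm for XOS bidders defends a bundle with a deterministic vector $z$ of supporting prices. Example 2 shows why this does not extend. A uniformly random subspace of codimension $i$ contains any given item with probability at most $2^{-i}$. Hence, for any $z$, some such subspace $H$ has $z(H\setminus\{0\})\le2^{-i}|z|$. A competitor who outbids $z$ on $H$ leaves the bidder a value of at most $i$.

With $i=\lceil2\log_2d\rceil$, the competitor needs only about $|z|/d^2$ to reduce the value from $d$ to $O(\log d)$. The attack relies on choosing $H$ with knowledge of $z$. Against the lottery of Lemma 1, a competitor who knows the law but not the draw must spend a constant fraction of $d$ to do the same damage.

## 10 Conclusion

We have shown that free cancellation suffices for a constant competitive ratio with arbitrary subadditive bidders. With a fee, the optimal ratio has the same order as for a single item. The same scores and prices give a one-pass auction with approximately efficient equilibria under any correlation. All three results rest on comparing a random bid vector with its replay, and on discounting scores so that the resulting guarantees can be added up.

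Three questions remain open. We do not know the exact value of $R(0)$, whether a deterministic algorithm can achieve a constant, or whether polynomially many demand queries suffice.

## A Derivations

*Proof of Lemma 1.* Rescale so that $v(S)=1$. Consider the finite zero-sum game in which the minimizer chooses $y\in\{0,\frac1K,\dots,1\}^S$, the maximizer chooses $z\in\{\frac1K,\dots,1+\frac1K\}^S$, and the payoff is

$$A(z,y)=v(\{z>y\})-|z|+|y|.$$

Given any mixed strategy of the minimizer, draw a replay $y'$ from it and play $z_j=y'_j+1/K$. Then $\{z>y\}=\{y'\ge y\}$. By (1), the expected payoff is at least $\frac12-m/K\ge\frac12-\varepsilon/2$. The minimax theorem gives one law for $z$ that attains this against every grid vector $y$.

To shorten the support we sample, as in Lipton and Young (1994). For fixed $y$, the values $A(\cdot,y)$ lie in an interval of length $1+|S|\le2m$. By Hoeffding's inequality, the average over $N$ independent draws falls more than $\varepsilon/2$ below its mean with probability at most $\exp(-N\varepsilon^2/(8m^2))$. There are at most $(K+1)^m$ grid vectors. So for $N>8m^3\varepsilon^{-2}\ln(K+1)$, the uniform law on some list of $N$ vectors satisfies (2) at every grid vector.

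Now let $y\in[0,1]^S$ be arbitrary. Rounding $y$ down to the grid leaves $\{z>y\}$ unchanged and does not increase $|y|$, so (2) holds for $y$. Finally, (2) at $y=0$ gives $|\sigma|\le\frac12+\varepsilon$. If some $y_j>1$, the right side of (2) is therefore negative, and (2) holds trivially. ∎

*Proof of Lemma 2.* Monotonicity is immediate from (3). Put $X=\sum_tP_t(S_t)$ and $Y=\sum_t|\sigma_t|$. Summing the increments in (3) gives

$$|P_{n+1}|=(\rho-1)X+\rho Y.$$

By induction, $P_{tj}=\sum_{s<t}(w_{tj}/w_{sj})\sigma_{sj}$. The terms of $\sum_tC_t$ with $s<t$ thus add up to $X$.

For the terms with $s>t$, fix $s$ and $j$. As $t$ runs backward over the earlier bidders who requested $j$, the ratio $w_{tj}/w_{sj}$ takes the values $\rho^{-1},\rho^{-2},\dots$, whose sum is at most $1/(\rho-1)$. Hence

$$\kappa\sum_tC_t\le\kappa X+\frac{\kappa Y}{\rho-1}=\kappa X+\frac Y2.$$

The sum in the lemma is therefore at least $(\lambda-\kappa)X+Y/2$. Since $\lambda-\kappa=\lambda(\rho-1)$ and $\frac12=\lambda\rho$, this equals $\lambda|P_{n+1}|$. ∎

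*Proof of Lemma 3.* If $S_t=\emptyset$, both sides are zero. Otherwise write $V=v_t(S_t)$ and drop the index $t$ from $\Psi,w,h,z$ and $\sigma$.

*Attainment.* For $x>0$, the set $\{a\ge0:L_i(x)>L_i(a)\}$ is an interval of the form $[0,a_0)$. So every item in the set that defines $\Psi$ at $g$ remains in that set near $g$. As $v_t$ is monotone and the lottery is finite, $\Psi$ is lower semicontinuous. It is also nonnegative, and $\langle w,g\rangle\to\infty$ as $|g|\to\infty$. The minimum in Step 3 is therefore attained.

*Rounding.* Suppose $x>\gamma a\ge0$. We claim that $L_i(x)>L_i(a)$ for some offset $i$. This is clear if $a=0$. Otherwise the interval $(\log_\gamma a,\log_\gamma x]$ contains an integer, and its residue modulo $\ell$ is such an offset.

The $\ell$ sets in the definition of $\Psi(g)$ therefore cover $\{j\in S_t:z_j>\gamma w_jg_j\}$. Assumption 1 and Lemma 1 give

$$\ell\,\Psi(g)\ \ge\ (\tfrac12-\varepsilon)V+|\sigma|-\gamma\langle w,g\rangle\qquad\text{for all } g\ge0. \tag{6}$$

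*The final bundle.* For $j\in S_t$, let $q_j=\max_{s>t}b_{sj}$ and $g'_j=\max\{g_{tj},\,q_j/r\}$. Suppose that an item $j\in I_t$ is later taken by bidder $s$. Then

$$L_k(b_{sj})>L_k(g_{sj})\ge L_k(h_{sj})\ge L_k(b_{tj}).$$

Since $L_k(x/r)=L_k(x)-1$, it follows that $L_k(q_j/r)\ge L_k(b_{tj})$. Consequently

$$F_t\supseteq\{j\in S_t:\ L_k(b_{tj})>L_k(g'_j)\}.$$

Condition on $\xi_t=1$ and on all other bidders' scores, and write $\mathbb E'$ for the conditional expectation. This fixes $h,q,g_t$ and $g'$. Requests and lotteries are deterministic, and scores do not depend on $k$, so the pair $(k,z)$ keeps its original law. Thus $\mathbb E'v_t(I_t)=\Psi(g_t)$ and $\mathbb E'v_t(F_t)\ge\Psi(g')$, which gives

$$\mathbb E'\,\Pi_t\ \ge\ \Psi(g')-f\bigl(\Psi(g_t)-\Psi(g')\bigr). \tag{7}$$

*Withholding.* Both $h$ and $g'$ are feasible in Step 3. Comparing $g_t$ with $h$, and using $0\le\Psi\le V$, gives

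$$\gamma\langle w,g_t\rangle\le\gamma\langle w,h\rangle+\varepsilon V. \tag{8}$$

Comparing $g_t$ with $g'$, and using $g'\le g_t+q/r$, gives

$$\Psi(g_t)-\Psi(g')\le\frac{\gamma}{\varepsilon r}\langle w,q\rangle. \tag{9}$$

*Combining the bounds.* Apply (6) at $g'$, use $g'\le g_t+q/r$ again, and substitute (8) and (9) into (7). The result is

$$\ell\,\mathbb E'\,\Pi_t\ \ge\ \alpha V+|\sigma|-\gamma\langle w,h\rangle-\gamma\,\frac{1+f\ell/\varepsilon}{r}\,\langle w,q\rangle.$$

By (5) the fraction is at most one. Also $h_j+q_j\le\sum_{s\ne t}b_{sj}$, so (4) gives $\mathbb E\langle w,h+q\rangle\le\theta C_t$. The event $\xi_t=1$ has probability $\theta$ and is independent of the other scores, and $\Pi_t=0$ off this event. Since $\gamma\theta=\kappa$, the lemma follows. ∎

*Proof of Theorem 1.* Let $O_1,\dots,O_n$ be an optimal allocation. Using in turn Lemmas 3 and 2, the choice of $S_t$, and the monotonicity of prices together with the disjointness of the $O_t$,

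$$\begin{aligned}
\frac\ell\theta\,\mathbb E\sum_t\Pi_t&\ \ge\ \sum_t\bigl(\alpha v_t(S_t)-\lambda P_t(S_t)\bigr)+\lambda|P_{n+1}|\\
&\ \ge\ \sum_t\bigl(\alpha v_t(O_t)-\lambda P_t(O_t)\bigr)+\lambda|P_{n+1}|\ \ge\ \alpha\,\mathrm{OPT}.
\end{aligned}$$

The ratio is $\ell/(\theta\alpha)=\gamma\ell/(\kappa\alpha)$, which equals the stated $c$.

If $f=0$, condition (5) always holds. Take $\ell=1$ and let $\gamma\downarrow1$ and $\varepsilon\downarrow0$.

For general $f$, take $\varepsilon=1/8$, $\gamma=4$ and $\ell=\lceil\log_2(2+4f)\rceil$. Since $2^\ell\ge2\ell$, we have $4^\ell\ge2\ell(2+4f)\ge1+8f\ell$, which is (5). Then $c=8(4+4\sqrt2)\ell<78\ell$, and $\ell\le3+\log_2(1+f)$. ∎

*Proof of Theorem 2.* It suffices to bound every deterministic algorithm on a random instance.

(i) There is one item. Let $J=\lfloor\log_2(1+f)\rfloor$, and draw $N\in\{0,\dots,J\}$ with $\Pr(N\ge i)=2^{-i}$. Bidder $i\in\{0,\dots,J\}$ has value $2^i$ if $i\le N$, and zero otherwise. Then $\mathbb E[\mathrm{OPT}]=1+J/2$.

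Let $i_1<\dots<i_d$ be the bidders the algorithm accepts when $N=J$. If there are none, its payoff is zero. Otherwise, on the event $N\ge i_a$ it accepts $i_a$ and, if $a\ge2$, has cancelled $i_{a-1}$. Its expected payoff is therefore at most

$$1+\sum_{a=2}^d\bigl(1-(1+f)\,2^{\,i_{a-1}-i_a}\bigr)\le1,$$

because $2^{\,i_a-i_{a-1}}\le2^J\le1+f$.

(ii) Let $U=\{1,\dots,n^2\}^n$, and let the items be all functions $x:U\to\{1,\dots,n\}$. Define the *slab* $B(t,u)=\{x:x(u)=t\}$. Slabs with the same $u$ and different $t$ are disjoint. Slabs with different $u$ always intersect.

Draw $u^*$ uniformly from $U$, and let $Q_t$ be the set of $u$ that agree with $u^*$ in the first $t$ places. Set $v_t(T)=2$ if $T\supseteq B(t,u)$ for some $u\in Q_t$, and $v_t(T)=1$ for every other nonempty $T$. These valuations satisfy Assumption 1. The slabs $B(t,u^*)$ show that $\mathrm{OPT}=2n$.

Call $u$ *live* at a given moment if two distinct bidders $s,s'$ hold all of $B(s,u)$ and $B(s',u)$, respectively. At most one $u$ is live at a time, since otherwise two distinct bidders would hold intersecting slabs.

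Suppose three bidders finish with value 2, the last of them being $t$. Their slabs share the same $u$. Because bundles only shrink, this $u$ was live just before $t$ arrived, and it lies in $Q_t$. The live element at that moment is determined by the first $t-1$ places of $u^*$. So for each $t$ this event has probability at most $1/n^2$.

With probability at least $1-1/n$, then, at most two bidders finish with value 2. The expected final welfare, and hence the expected payoff, is at most $n+3$. Let $n\to\infty$. ∎

*Proof of Theorem 3.* Write $\beta=\frac12-\varepsilon$. Fix all messages, and suppose bidder $t$'s message is safe with set $S$. When $\xi_t=1$ she wins $\{z_t>y\}$, where $y_j=w_{tj}\max_{s\ne t}b_{sj}$ is independent of $z_t$. By (2) and (4), her expected value is at least

$$\kappa\bigl(\beta v_t(S)+|\sigma_t|-\kappa C_t\bigr).$$

After subtracting $\pi_t$, her expected utility is at least $\kappa(\beta v_t(S)-\lambda P_t(S))$, whatever the later messages are. The same holds for the empty message.

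She observes $P_t$ before moving, so she can choose $S$ to maximize this expression. Her strategy does not affect the joint law of $P_t$ and the types. Let $O_1,\dots,O_n$ be optimal for the realized types. Her equilibrium expected utility is then at least

$$\kappa\,\mathbb E\max_S\bigl(\beta v_t(S)-\lambda P_t(S)\bigr)\ \ge\ \kappa\,\mathbb E\bigl[\beta v_t(O_t)-\lambda P_{n+1}(O_t)\bigr],$$

where all prices are those of equilibrium play. Summing over bidders, total expected utility is at least $\kappa\beta\,\mathbb E[\mathrm{OPT}]-\kappa\lambda\,\mathbb E|P_{n+1}|$.

Lemma 2 applies to arbitrary messages, so expected revenue is at least $\kappa\lambda\,\mathbb E|P_{n+1}|$. Welfare is utility plus revenue, and $\kappa\beta=(1-2\varepsilon)/(4+4\sqrt2)$. ∎
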